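\documentclass[11pt]{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{construction}[thm]{Construction}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\sse}{\subseteq}
\newcommand{\lr}{\longrightarrow}
\newcommand{\BM}{\mathrm{BM}}

\begin{document}

\begin{abstract}
We prove that $\CP^n$, $n\geq4$, contains symplectic hypersurfaces which are smoothly isotopic, but not symplectically isotopic, to a complex hypersurface. The same holds in every simply connected projective manifold of these dimensions. The hypersurfaces are built so as to avoid a Liouville domain which has no exact embedding into a Weinstein manifold, and their smooth isotopy class is determined by ambient surgery.
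\end{abstract}

\title[Non-simplicity of projective hypersurfaces]{Symplectic non-simplicity\\ of projective hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{sec:intro}

A symplectic hypersurface is a closed symplectic submanifold of real codimension two. The basic examples are the smooth divisors of a projective manifold. S.K.~Donaldson \cite{Don} constructed symplectic hypersurfaces in every closed integral symplectic manifold, and D.~Auroux \cite{Aur} showed that in high degree the outcome of this construction is unique up to symplectic isotopy.

The symplectic isotopy problem asks how far an arbitrary symplectic hypersurface can be from these models. In $\CP^2$, the method of M.~Gromov \cite{Gro} led B.~Siebert and G.~Tian \cite{ST} to prove that symplectic surfaces of degree at most $17$ are symplectically isotopic to complex curves. In other ambient manifolds there are infinite families of homologous, non-isotopic symplectic hypersurfaces, found by R.~Fintushel and R.~Stern \cite{FS} and I.~Smith \cite{Smi} in dimension four, and by T.~Oba \cite{Oba} in dimension six. The members of these families are told apart by their smooth topology.

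This leaves the purely symplectic part of the problem: {\em if a symplectic hypersurface of $\CP^n$ is smoothly isotopic to a complex one, is it symplectically isotopic to it?} We answer this question in the negative for all $n\geq4$.

\begin{thm}\label{thm:main}
Let $M$ be a simply connected projective manifold of complex dimension $n\geq4$, for instance $\CP^n$. Let $\cL\lr M$ be a very ample line bundle and $\omega$ a K\"ahler form in the class $c_1(\cL)$. There is an integer $N>0$ such that, for every sufficiently large multiple $k$ of $N$, there exists a symplectic hypersurface $X\sse(M,\omega)$ with the following properties:
\begin{itemize}
\item[1.] $X$ is smoothly isotopic to the smooth divisors of the linear system $|\cL^k|$.
\item[2.] No symplectomorphism of $(M,\omega)$ maps $X$ to a complex hypersurface.
\end{itemize}
In particular, $X$ is not isotopic to a complex hypersurface through symplectic hypersurfaces.
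\end{thm}

Call a smooth isotopy class {\em simple} if it contains at most one symplectic isotopy class. Theorem \ref{thm:main} says that the class of the Fermat hypersurface is non-simple in infinitely many degrees. We know of no earlier example in a projective space.

\begin{remark}
The degrees in Theorem \ref{thm:main} are not effective. The proof does not cover $n=3$, where the hypersurfaces are $4$-manifolds and the surgery arguments are unavailable.\hfill$\Box$
\end{remark}

The proof has three parts. First, we construct a Liouville domain $U$, with the connectivity of a Weinstein domain, which embeds symplectically in a Darboux ball but has no exact embedding into a Weinstein manifold. Second, we modify Donaldson's sections to obtain a hypersurface $X$ which satisfies the Lefschetz hyperplane theorem and whose complement contains $U$ as an exact subdomain. Since the complement of an ample divisor is Stein, this gives the second property. Third, we prove a uniqueness theorem for smooth codimension-$2$ submanifolds, which gives the first.

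\begin{remark}
The domain $U$ is derived from the torus bundle domains of H.~Geiges \cite{Gei} and Y.~Mitsumatsu \cite{Mit}, whose Floer theory is studied in \cite{CLMM}. S.~Xu \cite{Xu} has recently constructed a Liouville manifold which is diffeomorphic, but not symplectomorphic, to a Weinstein manifold. Our argument requires an obstruction to exact embeddings, and we prove the one we need in Section \ref{sec:domain}. The device of playing the algebraicity of a family of objects against a periodicity goes back to P.~Seidel \cite{SeiFlux}. The second part has antecedents in \cite{AGM}, where the hypersurfaces avoid an isotropic submanifold, and in E.~Giroux's hyperplane sections of $T^4$ with non-Weinstein complement \cite{Gir}.\hfill$\Box$
\end{remark}

{\bf Organization.} Section \ref{sec:background} collects the results that we quote. Section \ref{sec:domain} constructs $U$ and proves the embedding obstruction. Section \ref{sec:avoid} produces the symplectic hypersurfaces, Section \ref{sec:smooth} studies smooth isotopy classes, and Section \ref{sec:mainproof} proves Theorem \ref{thm:main}.

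\section{Preliminaries}\label{sec:background}

\subsection{Liouville domains and hypersurfaces}

We follow \cite{CE} for Liouville and Weinstein structures, and round corners without comment. The Liouville flow is denoted by $\phi_t$. Embeddings between Liouville domains and manifolds are of codimension zero, and an embedding is {\em exact} if it preserves the Liouville forms up to an exact $1$-form. We need two flexibility results.

\begin{thm}\label{thm:flex}
Let $n\geq3$.
\begin{itemize}
\item[1.] {\rm(\cite{EOY})} If $\widehat Q$ is a Liouville manifold of dimension $2n-2$ with the homotopy type of a complex of dimension at most $n-1$, then $\widehat Q\times\C$ is symplectomorphic to a flexible Weinstein manifold.
\item[2.] {\rm(\cite{EM})} If a flexible Weinstein domain of dimension $2n$ has a smooth embedding into $\C^n$ whose differential is homotopic to a symplectic bundle isomorphism, then it has a symplectic embedding into $\C^n$.
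\end{itemize}
\end{thm}

\begin{definition}
A {\em hypersurface} in a closed oriented $2n$-manifold $M$ is a closed oriented submanifold $X$ of codimension two. Its exterior $E(X)$ is the complement of an open tubular neighborhood. We say that $X$ is {\em taut} if the pair $(E(X),\dd E(X))$ is $(n-1)$-connected.\hfill$\Box$
\end{definition}

Smooth ample divisors are taut, since their exteriors are Stein domains. Suppose that $X$ is taut, $n\geq4$, and $M$ is simply connected. Then $M$ is obtained from $X$ by attaching cells of dimension at least $4$. Thus $X$ is connected and simply connected, and $\pi_2(X)=\pi_2(M)$. The group $\pi_1(E(X))=\pi_1(\dd E(X))$ is generated by a meridian. If the class dual to $X$ is non-zero, the order of this cyclic group is the divisibility of that class.

\subsection{Asymptotically holomorphic sections}

Let $(M,\omega)$ be closed, $J$ a compatible almost complex structure, and $\cL$ a Hermitian line bundle with a connection of curvature $-2\pi i\omega$. When working with $\cL^k$, all norms and distances refer to the metric $k\,\omega(\cdot,J\cdot)$. Sections $s_k$ of $\cL^k$ are {\em asymptotically holomorphic} if
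\begin{equation}\label{eq:AH}
|s_k|+|\nabla s_k|+|\nabla^2s_k|\leq C,\qquad |\db s_k|+|\nabla\db s_k|\leq Ck^{-1/2},
\end{equation}
with $C$ independent of $k$. They are {\em uniformly transverse} on a submanifold $Y$ if there is $\eta>0$ such that, for $k$ large, $\nabla s_k|_{TY}$ has a right inverse of norm at most $1/\eta$ at the points of $Y$ where $|s_k|\leq\eta$.

J.-P.~Mohsen \cite{Moh} proved that such sections exist for every closed real submanifold $Y\sse M$. By \cite{Don} and \cite[Theorem 2]{Aur}, any asymptotically holomorphic sequence can be made uniformly transverse on $M$ by an arbitrarily $C^1$-small asymptotically holomorphic perturbation. Applying these two results in turn gives the following.

\begin{thm}[\cite{Aur,Don,Moh}]\label{thm:transv}
For every closed submanifold $Y\sse M$ there are asymptotically holomorphic sections which are uniformly transverse both on $Y$ and on $M$.
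\end{thm}

\subsection{Wrapped Floer theory}\label{ssec:floer}

Let $W$ be a Weinstein manifold of finite type. Let $\la$ differ from its Liouville form by the differential of a compactly supported function, and let $U_0\sse W$ be a compact domain such that $(U_0,\la)$ is a Liouville domain. Fix a compatible cylindrical almost complex structure $J_0$ on a two-sided collar of $\dd U_0$. A closed connected Lagrangian $L$ in the interior of $U_0$ is {\em admissible} if $\pi_1(L)\lr\pi_1(U_0)$ is injective. It need not be exact.

\begin{lemma}\label{lem:nodisks}
Let $J$ be a compatible almost complex structure equal to $J_0$ near $\dd U_0$. Every $J$-holomorphic disk in $W$ with boundary on an admissible Lagrangian is constant.
\end{lemma}

\begin{proof}
The disk lies in $U_0$ by the integrated maximum principle \cite[Lemma 7.2]{AS}. Its boundary is then contractible in $U_0$, and hence in $L$. Since $\la|_L$ is closed, the disk has area zero.
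\end{proof}

Consider the Novikov field
$$\La=\Big\{\sum c_iT^{a_i}\;:\;c_i\in\F_2,\ a_i\in\R,\ a_i\to\infty\Big\}.$$
We use the ungraded wrapped Fukaya category over $\La$, defined with Hamiltonians that are linear at infinity, each curve being weighted by $T$ to the power of its topological energy \cite{AS,RS}. The objects are the exact Lagrangians that are conical at infinity, and the admissible Lagrangians. Outside a compact set, the Hamiltonian vector fields and the almost complex structures are invariant under $\phi_t$. Inside it, the perturbation data may depend on the tuple of objects, as in \cite{Sei}. Along boundary components labeled by an admissible Lagrangian, we require that $J=J_0$ near $\dd U_0$.

The cited constructions are written for exact or monotone Lagrangians. Over $\La$, the role of that hypothesis is to control sphere and disk bubbles. Here there are none, by the exactness of $W$ and Lemma \ref{lem:nodisks}. The constructions therefore apply, and have the usual properties:

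\begin{itemize}
\item[(F1)] After rescaling each chord by the power of $T$ given by its action, the structure constants among exact objects lie in $\F_2$.
\item[(F2)] If $L$ is admissible, then $H\hom(L,L)\cong H^*(L;\La)\neq0$. For every object $K$, the space $H\hom(K,L)$ is finite-dimensional, and it vanishes if $K\cap L=\emptyset$.
\item[(F3)] Two admissible objects are isomorphic if they differ only in their perturbation data, or by a Hamiltonian isotopy supported in the interior of $U_0$.
\end{itemize}

\begin{prop}\label{prop:generation}
Every admissible Lagrangian is a direct summand of a finite twisted complex of cocores of the critical handles of $W$.
\end{prop}

\begin{proof}
The open--closed map from the Hochschild homology of the cocores to $SH^*(W)$ is an isomorphism \cite{CDGG,Gan,GPS}, so its image contains the unit. This statement concerns exact objects only, and by (F1) it persists over $\La$. Abouzaid's criterion \cite{Abo}, proven over the Novikov field in \cite{RS}, deduces from it that the cocores split-generate $L$. The Lagrangian $L$ enters that proof through two facts: the closed--open map $SH^*(W)\lr H\hom(L,L)$ is unital, and the Cardy relation holds. Both are read from the ends of one-dimensional moduli spaces, of disks and annuli respectively, with boundary on $L$ and on the cocores. The maximum principle at infinity is unaffected, since $L$ is compact. Lemma \ref{lem:nodisks} excludes bubbling on $L$, so below each energy level these spaces have exactly the ends listed in \cite{Abo,RS}.
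\end{proof}

\section{A Liouville domain with a periodic Lagrangian}\label{sec:domain}

\subsection{The domain}

Choose $A\in SL_2(\Z)$ with eigenvalues $e^{\pm\tau_0}$, $\tau_0>0$. Let $(x,y)$ be linear coordinates on the universal cover of $T^2$ in which $A(x,y)=(e^{-\tau_0}x,e^{\tau_0}y)$. On $\widetilde V=T^2\times\R_z\times[-1,1]_s$ consider
$$\la_V=e^z\,dx+se^{-z}\,dy.$$
The form $d\la_V$ is symplectic, and the Liouville field is $\dd_z+2s\,\dd_s$. The map $(v,z,s)\mapsto(Av,z+\tau_0,s)$ preserves $\la_V$, and the quotient $V$ is the Liouville domain of \cite{Gei,Mit}. Its tangent bundle is symplectically trivial, because $e^{-z}\dd_x$ and $e^z\dd_y$ frame a Lagrangian subbundle. The tori $T_c=\{z=c,\ s=0\}$ are Lagrangian, and $\phi_t(T_c)=T_{c+t}$.

The domain $V$ has cohomology above the middle dimension. We remove it by twisting with a surface.

\begin{construction}\label{con:U}
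Let $\zeta=e^{i\pi/3}$, let $\Sigma$ be the torus $\C/\Z[\zeta]$ minus a small round disk about $0$, and let $h:\Sigma\lr\Sigma$ be multiplication by $\zeta$. Then $h^6=\mathrm{id}$, and $h^*-1$ is invertible on $H^1(\Sigma;\Z)$ since $\zeta-1=\zeta^2$. By averaging, choose an $h$-invariant Liouville form $\beta$ on $\Sigma$. Define the $6$-dimensional Liouville domain
$$Q_0=(\widetilde V\times\Sigma,\ \la_V+\beta)\big/\,(v,z,s,w)\sim(Av,z+\tau_0,s,h(w)).$$
Its boundary is connected and carries its fundamental group. The line bundle tangent to $\Sigma$ is pulled back from the mapping torus of $h$, whose second cohomology is $\operatorname{coker}(h^*-1)=0$. Thus $TQ_0$ is symplectically trivial.

Attach subcritical Weinstein $2$-handles along isotropic circles generating $\pi_1(\dd Q_0)$. The framings of each handle form a torsor over $\pi_1(U(1))\cong\pi_1(U(3))$, so we can choose them such that the trivialization extends. Call the result $Q$.

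Finally, let $\mathbb A=([-a,a]\times\R/\Z,\ p\,d\theta)$ be an annulus, and for $n\geq4$ set
$$U_0=Q_0\times\mathbb A^{n-3}\ \sse\ U=Q\times\mathbb A^{n-3}.$$
We allow any $a>0$ and any positive multiple of the Liouville form of $Q$.\hfill$\Box$
\end{construction}

\begin{lemma}\label{lem:topU}
The pair $(U,\dd U)$ is $(n-1)$-connected. The domain $Q$ is simply connected, and $Q\times D^2$ embeds symplectically in $\C^4$.
\end{lemma}

\begin{proof}
The domain $Q_0$ is homotopy equivalent to the mapping torus of $A\times h$ on $T^2\times\Sigma$. By the Wang sequence, $H^j(Q_0;\Z)=0$ for $j\geq5$, and
$$H^4(Q_0;\Z)=\operatorname{coker}\big(1\otimes h^*-1\ \text{ on }H^2(T^2)\otimes H^1(\Sigma)\big)=0.$$
These groups are unchanged by $2$-handles, so $H_j(Q,\dd Q)=H^{6-j}(Q)=0$ for $j\leq2$. Both $Q$ and $\dd Q$ are simply connected, and hence $(Q,\dd Q)$ is $2$-connected. Up to homotopy, $Q$ is therefore built from $\dd Q$ with cells of dimension at least $3$, and $\mathbb A$ is built from $\dd\mathbb A$ with cells of dimension at least $1$. Taking products proves the first claim.

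By Smale's theorem, $Q$ has a handle decomposition with indices at most $3$. Let $\widehat Q$ be its completion. The Smale--Hirsch theorem gives an immersion $\widehat Q\times\C\lr\C^4$ whose differential is homotopic to a symplectic trivialization. Generically it embeds a neighborhood of the $3$-dimensional spine. Shrinking $\widehat Q\times\C$ into this neighborhood turns it into an embedding. By the first part of Theorem \ref{thm:flex}, the compact set $Q\times D^2$ lies in a flexible Weinstein domain inside $\widehat Q\times\C$, and the second part applies to that domain.
\end{proof}

\begin{lemma}\label{lem:periodic}
Let $\tau=6\tau_0$. There is a Lagrangian torus $L$ in the interior of $U_0$ such that:
\begin{itemize}
\item[1.] $\pi_1(L)\lr\pi_1(U_0)$ is injective,
\item[2.] $\phi_t(L)\cap L=\emptyset$ for $-\tau_0<t<0$, and
\item[3.] $\phi_{-\tau}(L)$ is Hamiltonian isotopic to $L$ in the interior of $U_0$.
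\end{itemize}
\end{lemma}

\begin{proof}
Take a non-separating simple closed curve in $\Sigma$. Both of its sides reach the infinite-area end of the completion, so it can be isotoped until the integral of $\beta$ vanishes. The backward Liouville flow then gives an exact curve $\gamma$ in the interior of $\Sigma$. Set
$$L=T_0\times\gamma\times\{p=0\}^{n-3}.$$
The first property holds because the fiber of a mapping torus is $\pi_1$-injective. The second is seen from the coordinate $z\in\R/\tau_0\Z$. Since $h^6=\mathrm{id}$, the torus $\phi_{-\tau}(L)$ is obtained from $L$ by replacing $\gamma$ with $\phi_{-\tau}(\gamma)$. The curves $\phi_t(\gamma)$, $-\tau\leq t\leq0$, are all exact, which proves the third.
\end{proof}

\subsection{The embedding obstruction}

For $t\in\R$, let $\sigma_t$ be the automorphism of $\La$ given by $T^a\mapsto T^{e^ta}$. It acts coordinatewise on $\La^r$, which we endow with the Zariski topology.

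\begin{lemma}\label{lem:descent}
A constructible set $B\sse\La^r$ which is invariant under $\sigma_\tau$, for some $\tau\neq0$, is invariant under every $\sigma_t$.
\end{lemma}

\begin{proof}
The fixed field of $\sigma_\tau$ is $\F_2$, because the exponents of a Novikov series cannot accumulate at $0$. For each $j$, the polynomials of degree at most $j$ vanishing on $B$ form a $\sigma_\tau$-invariant subspace. Its reduced echelon basis with respect to the monomials is unique, so it has coefficients in $\F_2$. Hence the closure $\overline B$ is invariant under every $\sigma_t$. If $B\neq\emptyset$, then $\overline B\setminus B$ is constructible, $\sigma_\tau$-invariant, and has strictly smaller closure. We conclude by Noetherian induction.
\end{proof}

\begin{prop}\label{prop:obstruction}
The domain $U$ has no exact embedding into a Weinstein manifold of finite type.
\end{prop}

\begin{proof}
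Suppose that $U\sse W$ is exact. After adding the differential of a compactly supported function, the Liouville form of $W$ extends that of $U$. We are then in the setting of Subsection \ref{ssec:floer}, and the torus $L$ of Lemma \ref{lem:periodic} is admissible. Fix perturbation data for the cocores $D_i$, and let $\cA$ be the resulting $A_\infty$-category over $\F_2$.

{\em Step 1: A constructible set.} By Proposition \ref{prop:generation}, there are a twisted complex $E$ over $\cA\otimes\La$ and closed morphisms $\iota:L\lr E$ and $\pi:E\lr L$ with $[\pi][\iota]=1_L$. Let $\delta$ be the differential of $E$, and let $p$ be a cocycle representing $[\iota][\pi]$.

Only finitely many generators of $\cA$ occur in $\delta$ and $p$. Regard their coefficients as unknowns. The Maurer--Cartan equation and the cocycle condition are finitely many polynomial equations over $\F_2$, and they define an affine scheme $Z$. Each $y\in Z(\La)$ gives a twisted complex $E_y$ with a closed endomorphism $p_y$. Write $(E,p)=(E_x,p_x)$. For an admissible Lagrangian $K$, define
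$$B(K)=\{y\in Z(\La)\;:\;\text{composition with }p_y\text{ is non-zero on }H\hom(E_y,K)\}.$$
By (F3), this set is independent of the data chosen for $K$, and is invariant under Hamiltonian isotopies in $U_0$.

By (F2), the module $\hom(-,K)$ over $\cA\otimes\La$ has a finite-dimensional minimal model. In that model, $H\hom(E_y,K)$ is the cohomology of a fixed finite-dimensional space, and both the differential and the action of $p_y$ are polynomial in $y$. Thus $B(K)$ is constructible.

We have $[\pi][p]=[\pi]\neq0$, whereas the action of $p$ on $H\hom(E,K)$ factors through $H\hom(L,K)$. Therefore
\begin{equation}\label{eq:detect}
x\in B(L),\qquad x\notin B(K)\ \text{ if }K\cap L=\emptyset.
\end{equation}

{\em Step 2: Scaling.} We claim that there is $\e>0$ such that, for every admissible $K$,
\begin{equation}\label{eq:scaling}
B(\phi_tK)=\sigma_t\big(B(K)\big),\qquad-\e<t<0.
\end{equation}
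Push forward the objects $D_i$ and $K$, with all their perturbation data, by $\phi_t$. The new data agree with the old at infinity. For $t$ small they still satisfy our condition near $\dd U_0$, because $J_0$ is cylindrical. The map $\phi_t$ identifies the moduli spaces, and it multiplies energies and actions by $e^t$. Hence the objects $D_i'=\phi_tD_i$ span a second copy $\cA'$ of $\cA$. Denoting by $(E'_y,p'_y)$ the copy of $(E_y,p_y)$, we obtain a $\sigma_t$-semilinear isomorphism
$$H\hom(E_y,K)\cong H\hom(E'_{\sigma_ty},\phi_tK),$$
which intertwines $p_y$ and $p'_{\sigma_ty}$. It remains to show that $(E'_y,p'_y)\cong(E_y,p_y)$ for all $y$, in a wrapped category containing both $\cA$ and $\cA'$.

For $t=0$ take the category in which each object of $\cA$ is repeated, with the same data. The universal twisted complex over $\F_2[Z]$ has a cohomological unit $u$. Regarded as a morphism between the two copies, in either direction, it gives cocycles $f$ and $g$ with
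\begin{equation}\label{eq:witness}
[g][f]=[u],\qquad[f][g]=[u'],\qquad[f][p]=[p'][f].
\end{equation}
Choose cochains witnessing these identities. Together with the cocycle conditions, they involve only finitely many structure constants.

For $t\neq0$, choose regular data for the mixed tuples of the $D_i$ and $D_j'$ which converge to the original data as $t\to0$. All these Lagrangians are exact. By Gromov compactness and regularity at $t=0$, each of our finitely many structure constants is unchanged for $|t|<\e$, where $\e$ does not depend on $y$ or $K$. The subcategories $\cA$ and $\cA'$ do not change at all, so $u$ and $u'$ remain units. Thus \eqref{eq:witness} still holds and gives the required isomorphism. Adding the object $\phi_tK$ to this category, with the data already chosen for it over $\cA'$, proves \eqref{eq:scaling}.

{\em Step 3: Conclusion.} Take $t=-\tau/j$ with $j$ large, and apply \eqref{eq:scaling} $j$ times. By Lemma \ref{lem:periodic},
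$$\sigma_{-\tau}\big(B(L)\big)=B(\phi_{-\tau}L)=B(L).$$
Lemma \ref{lem:descent} now gives $B(L)=\sigma_t(B(L))=B(\phi_tL)$. Since $\phi_tL$ is disjoint from $L$, this contradicts \eqref{eq:detect}.
\end{proof}

\section{Symplectic hypersurfaces avoiding a Liouville domain}\label{sec:avoid}

Let $(M^{2n},\omega)$ be closed, and let $\cL$ have a connection of curvature $-2\pi i\omega$. We shall expel the zeros of Donaldson's sections from a Liouville domain. This is done by adding a section which is holomorphic near the boundary of the domain and grows exponentially towards its interior.

\begin{prop}\label{prop:avoid}
Let $(U,\la)\sse M$ be a Liouville domain with $d\la=\omega$. Suppose that $\cL^N|_U$ has a unitary trivialization in which $\nabla=d-2\pi iN\la$. Then for every large multiple $k$ of $N$ there is a symplectic hypersurface $X$, dual to $k\,c_1(\cL)$ and disjoint from $U'=\phi_{-3}(U)$, such that:
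\begin{itemize}
\item[1.] $\la|_{U'}$ extends to a primitive of $\omega$ on $M\setminus X$.
\item[2.] If $(U,\dd U)$ is $(n-1)$-connected, then $X$ is taut.
\end{itemize}
\end{prop}

\begin{proof}
Use the Liouville flow to embed $(-\infty,1]_t\times Y$ in $U$, with $\dd U=\{t=1\}$ and $\la=e^t\alpha$. Sets of the form $\{t\leq c\}$ are understood to include the skeleton, and sets of the form $\{t\geq c\}$ to include $M\setminus U$. Thus $U'=\{t\leq-2\}$. Choose $J$ cylindrical on $[-2,1]\times Y$, so that it preserves $\xi=\ker\alpha$ and $dt+i\alpha$ has type $(1,0)$.

Let $s=s_k$ be given by Theorem \ref{thm:transv} for the submanifold $\{0\}\times Y$. There is $\eta>0$ such that, for $k$ large,
\begin{equation}\label{eq:T}
|s|+|\nabla s|\geq\eta\ \text{ on }M,\qquad|s|+\big|\nabla s|_\xi\big|\geq\eta\ \text{ on }\{0\}\times Y.
\end{equation}
For the second inequality, compose $\nabla s|_{TY}$ with a unit real covector that annihilates the image of the Reeb field.

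In the trivialization of $\cL^k|_U$, set $\rho=\exp(-2\pi k(e^t-1))$ for $-2\leq t\leq1$, and extend $\rho$ over $U'$ as a positive function. For $-2\leq t\leq 1$ we have
\begin{equation}\label{eq:rho}
\nabla\rho=-2\pi ke^t(dt+i\alpha)\,\rho.
\end{equation}
In particular $\db\rho=0$ and $\nabla\rho|_\xi=0$ there. Define
$$u=\chi_-(t)\,s+\chi_+(t)\,\rho,$$
where $\chi_-$ is $0$ on $\{t\leq-2\}$ and $1$ on $\{t\geq-1\}$, while $\chi_+$ is $1$ on $\{t\leq1/2\}$ and $0$ near $\{t\geq1\}$. For $k$ large, $u$ has no zeros on $\{t\leq-1\}$. We claim that on $\{t\geq-1\}$,
\begin{equation}\label{eq:u}
|\db u|+|\nabla\db u|=O(k^{-1/2}),\qquad|u|+|\nabla u|\geq\eta/2.
\end{equation}
The first estimate follows from \eqref{eq:AH}, since $\rho$ and its derivatives are exponentially small where $d\chi_+\neq0$. For the second, fix a large constant $C'$ and consider three cases.
\begin{itemize}
\item[-] If $t\geq k^{-3/4}$, then $\chi_+\rho$ and its derivative are $O(k^{1/2}\exp(-2\pi k^{1/4}))$. The first inequality in \eqref{eq:T} applies.
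\item[-] If $t\leq k^{-3/4}$ and $\rho\geq C'k^{-1/2}$, then \eqref{eq:rho} gives $|\nabla\rho|\geq c\,k^{1/2}\rho\geq c\,C'$, for a fixed $c>0$. This exceeds $|\nabla s|+\eta$ if $C'$ is large.
\item[-] If $t\leq k^{-3/4}$ and $\rho<C'k^{-1/2}$, then $t>0$, and the point lies at distance $O(k^{-1/4})$ from $\{0\}\times Y$. Here $u=s+O(k^{-1/2})$ and $\nabla u|_\xi=\nabla s|_\xi$. The second inequality in \eqref{eq:T} applies, by the $C^2$-bound in \eqref{eq:AH}.
\end{itemize}
This proves \eqref{eq:u}. Hence $|\db u|<|\dd u|$ along $X=u^{-1}(0)$, and $X$ is a symplectic hypersurface dual to $k\,c_1(\cL)$.

On $M\setminus X$ consider the complex $1$-form $\vartheta=\nabla u/u$. It satisfies $d\vartheta=-2\pi ik\omega$. Thus $-(2\pi k)^{-1}\operatorname{Im}\vartheta$ is a primitive of $\omega$. It equals $\la$ on $U'$, where $u$ is real and positive. This is the first property.

For the second we follow the argument of \cite{Don}. The function $f=-\log|u|^2$ is proper and bounded below on $\{t\geq-1\}\setminus X$, and $\dd_tf>0$ along $\{t=-1\}$. At a critical point $\operatorname{Re}\vartheta=0$, so $|\dd u|=|\db u|=O(k^{-1/2})$, and \eqref{eq:u} gives $|u|\geq\eta/3$. Since
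$$d^cf=-df\circ J=-2\operatorname{Im}\vartheta+4\operatorname{Im}\vartheta^{0,1},$$
at such a point we obtain $dd^cf=4\pi k\omega+O(k^{-1/2})$. Consequently
$$\operatorname{Hess}f(v,v)+\operatorname{Hess}f(Jv,Jv)>0,\qquad v\neq0.$$
A subspace on which the Hessian is non-positive therefore contains no complex line, and has dimension at most $n$. After a small perturbation, $f$ is Morse with all indices at most $n$.

Reading $f$ from the top, $E(X)$ is obtained from $\dd E(X)$ by attaching handles of index at least $n$, and then gluing in $\{t\leq-1\}\cong U$ along its boundary. If $(U,\dd U)$ is $(n-1)$-connected, the last step also adds only cells of dimension at least $n$, up to homotopy. Hence $X$ is taut.
\end{proof}

\section{Smooth isotopies of taut hypersurfaces}\label{sec:smooth}

In this section $M$ is a closed, oriented, simply connected manifold of dimension $2n=2m+2$, with $m\geq3$. We write $X\simeq X'$ for smoothly isotopic hypersurfaces.

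The standard $S^m\times S^m\sse S^{2m+1}\sse S^{2m+2}$ has two compressing disks in $S^{2m+1}$, namely $e=\{pt\}\times D^{m+1}$ and $f=D^{m+1}\times\{pt\}$. They meet in one boundary point. The {\em stabilization} $X^{(1)}$ of a connected hypersurface is defined by
$$(M,X^{(1)})=(M,X)\,\#\,(S^{2m+2},S^m\times S^m),$$
and $X^{(r)}$ denotes its $r$-fold iterate. A {\em trivial handle} of a hypersurface is a pair of disks along which it has the same germ as this model along $e\cup f$. A regular neighborhood of the two disks is a ball which exhibits the hypersurface as a stabilization. Removing neighborhoods of $e$ and $f$ from $E(X^{(1)})$ leaves $E(X)$, so stabilization preserves tautness. It changes the Euler characteristic by $2(-1)^m$.

\begin{thm}\label{thm:smooth}
Let $X_0,X_1\sse M$ be taut hypersurfaces with $\chi(X_0)=\chi(X_1)$, dual to the same non-zero class of divisibility $\nu$. If $X_0$ has $2\nu$ disjoint trivial handles, then $X_0\simeq X_1$.
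\end{thm}

The proof uses the ambient surgery of M.~Kato and Y.~Matsumoto \cite{KM,Mat}. Stable uniqueness results for taut submanifolds go back to M.~Freedman \cite{Fre}. We prove the stable statement that we need, and then cancel the stabilizations.

\subsection{Stable isotopy}

A {\em $j$-handle} on $X$ is an embedded $D^j\times D^{2m+1-j}\sse M$ which meets $X$ cleanly in $S^{j-1}\times D^{2m+1-j}$, compatibly with the orientation. Surgery along a handle $h$ produces a hypersurface $X+h$. A handle is determined up to isotopy by its core and by a vector field along the core normal to the handle. This field is prescribed along the boundary and takes values in a sphere $S^{2m+1-j}$. For $j\leq m$ it is thus unique up to homotopy. We use three consequences of general position.

\begin{itemize}
\item[(S1)] Homologous hypersurfaces are related by a sequence of handles of non-decreasing index, where handles of equal index are disjoint and attached simultaneously. Indeed, the hypersurfaces cobound a codimension-$2$ submanifold of $M\times[0,1]$, on which we make the height function Morse. If a $j$-handle follows an $i$-handle with $j\leq i$, its core generically misses the earlier cocore, so the two handles commute.
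\item[(S2)] Two handles of index at most $m$ on the same hypersurface can be made disjoint.
\item[(S3)] For $j\leq m$, a homotopy $(D^j,S^{j-1})\lr(E(X),\dd E(X))$ between cores, or between disjoint families of cores, can be deformed to an isotopy of cores. The relevant inequalities are $2j+1<2m+2$ in the interior, and $2(j-1)+1<2m$ for the boundary projected to $X$.
\end{itemize}

If $X$ is taut, (S3) shows that any disjoint family of $j$-handles with $j\leq m$ is isotopic to a family of standard ones in small disjoint balls. A standard $j$-handle is cancelled by a $(j+1)$-handle, and a standard $m$-handle produces a stabilization.

\begin{lemma}\label{lem:stable}
If $X_0$ and $X_1$ are taut and homologous, then $X_0^{(r_0)}\simeq X_1^{(r_1)}$ for some $r_0,r_1$.
\end{lemma}

\begin{proof}
We show by induction on $j\leq m$ that some hypersurface $Y$ is obtained from each $X_i$ by handles with indices in $[j,m]$. For $j=0$, stop the sequence in (S1) after the $m$-handles. Read backwards, the remaining handles have index at most $m$.

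Suppose that the claim holds for some $j<m$, and order the handles by index. The $j$-handles on $X_i$ are standard. Let $h_i$ be a family of $(j+1)$-handles cancelling them. By (S2), we can carry $h_i$ past all the later handles, and make $h_0$ and $h_1$ disjoint on $Y$. Then $Y+h_0+h_1$ is obtained from each $X_i$ by handles with indices in $[j+1,m]$.

For $j=m$, the hypersurface $Y$ is an iterated stabilization of both $X_0$ and $X_1$.
\end{proof}

\subsection{Cancellation}

Let $X$ be taut, with $\pi_1(M\setminus X)=\Z/\nu$, and let $R=\Z[\Z/\nu]$. Using Borel--Moore homology with local coefficients, set
$$K(X)=H^{\BM}_{m+1}(M\setminus X;R)\cong\pi_{m+1}(E(X),\dd E(X)).$$
The isomorphism is the Hurewicz theorem. We denote an $(m+1)$-handle by its core $D$. After a choice of lift to the universal cover, it has a class in $K(X)$.

Extend $D$ slightly across $X$ and thicken it in the direction normal to the handle. This gives an $(m+2)$-ball meeting $X$ transversely in $\dd D$, whose boundary is a sphere $S(D)\sse M\setminus X$. Equivariant intersection with a lift of $S(D)$ is an $R$-linear map
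$$\ell_D:K(X)\lr R.$$
This is a version of the Seifert form of \cite{Mat}. For a trivial handle $(e,f)$, the sphere $S(e)$ meets $f$ in a single point, so $\ell_e$ is surjective.

\begin{lemma}\label{lem:dual}
Let $D,D'$ be $(m+1)$-handles on $X$, not necessarily disjoint. If $\ell_{D'}(D)=1$, then $X+D\simeq X+D'$.
\end{lemma}

\begin{proof}
Let $C\sse M\times[-1,1]$ have $X$ at height $0$, the trace of the surgery along $D$ below, and the trace of the surgery along $D'$ above. Starting from $X+D$, the cobordism $C$ has an $m$-handle with belt sphere $\dd D$, and an $(m+1)$-handle attached along $\dd D'$. Their intersection number is, up to sign, the ordinary intersection number $D\cdot S(D')=1$. All levels are simply connected, so $C$ is a product by the $h$-cobordism theorem.

The exterior of $C$ is built on $E(X+D)$ with one handle of index $m+1$ and one of index $m+2$; see \cite[Section 6.2]{GS}. The cocore of the first meets height $0$ in $D$, and the second is attached along $S(D')$. The relative chain complex over $R$ is therefore $R\lr R$, with differential $\pm\ell_{D'}(D)=\pm1$. Both ends include isomorphically on fundamental groups. Hence the exterior is an $s$-cobordism which is a product along its side, and this product structure extends.

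We obtain a pseudo-isotopy from the identity of $M$ to a diffeomorphism taking $X+D$ to $X+D'$. By Cerf's theorem \cite{Cerf}, this diffeomorphism is isotopic to the identity.
\end{proof}

\begin{lemma}\label{lem:cancel}
Let $X_0,X_1$ be taut, and suppose that $X_0$ has $2\nu$ disjoint trivial handles. If $X_0^{(1)}\simeq X_1^{(1)}$, then $X_0\simeq X_1$.
\end{lemma}

\begin{proof}
Let $X=X_0^{(1)}$. It has a trivial handle $(e',f')$ with $X+e'\simeq X_1$, and $\ell=\ell_{e'}$ is surjective. By Lemma \ref{lem:dual}, it suffices to find an $(m+1)$-handle $D$ with $\ell(D)=1$ and $X+D\simeq X_0$.

First we arrange that $\ell$ vanishes on a trivial handle. Write $X=X_-^{(r)}$ with $r=2\nu+1$ and $X_-^{(r-1)}\simeq X_0$. Place its trivial handles $(e_i,f_i)$ in one hyperplane of a chart, and lift the $e_i$ and the $f_i$ coherently on their respective sides. Consider
$$P=\Big\{x\in\Z^r:\sum x_i\,\ell(e_i)=0\Big\},\qquad P'=\Big\{y\in\Z^r:\sum y_i\,\ell(f_i)=0\Big\}.$$
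Since $R\cong\Z^\nu$ as a group, these are direct summands of corank at most $\nu$. Modulo any prime, the dot product $P\times P'\lr\Z$ has rank at least $r-2\nu=1$. By Smith normal form, there are $x\in P$ and $y\in P'$ with $x\cdot y=1$.

Sliding the $r$ standard $m$-handles over each other within the hyperplane acts on the $e_i$ by $SL_r(\Z)$, and on the $f_i$ by the inverse transpose. Some such change of basis has first pair $(\sum x_ie_i,\sum y_if_i)$. We thus obtain a trivial handle $(e,f)$ with
$$\ell(e)=\ell(f)=0,\qquad X+e\simeq X+f\simeq X_0.$$

Identify $X_0$ with $X+e$. Then $X=X_0+h$ for an $m$-handle $h$ with cocore $e$. The set $O=M\setminus(X_0\cup h)$ is open in both $M\setminus X$ and $M\setminus X_0$. Its complements in these are $D^m\times\operatorname{int}D^{m+1}$ and $\operatorname{int}D^m\times D^{m+1}$, respectively. The two long exact sequences in Borel--Moore homology give
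$$K(X)/Re\ \cong\ H^{\BM}_{m+1}(O;R)\ \cong\ K(X_0)\oplus Rf.$$
The map $\ell$ descends to this module and vanishes on $f$. Hence $\ell(v)=1$ for some $v\in K(X_0)$.

Represent $v$ as the trace of a loop of maps $(D^m,S^{m-1})\lr(E(X_0),\dd E(X_0))$, which starts at the core of $h$ and keeps a base point fixed. By (S3), we may take it to be a loop of cores. Extend it to an isotopy $\psi_t$ of $M$ preserving $X_0$. Since a core determines its handle up to isotopy, we can arrange that $\psi_1(h)=h$, and so $\psi_1(X)=X$. The chain swept out by $\psi_t(f)$ shows that $\psi_1(f)=f+v$ in $H^{\BM}_{m+1}(O;R)$, after reversing the loop if necessary. Thus $D=\psi_1(f)$ satisfies $\ell(D)=1$, and $X+D=\psi_1(X+f)\simeq X_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Apply Lemma \ref{lem:stable}. The equality of Euler characteristics forces $r_0=r_1$. Lemma \ref{lem:cancel} then removes the stabilizations one at a time.
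\end{proof}

\subsection{Trivial handles in complex hypersurfaces}

The divisibility of $k\,c_1(\cL)$ is linear in $k$, whereas the number of trivial handles grows at least quadratically.

\begin{lemma}\label{lem:many}
Let $(M,\cL)$ be as in Theorem \ref{thm:main}. There is an integer $q\geq2$ such that every smooth divisor in $|\cL^k|$ has $\lfloor k/q\rfloor^2$ disjoint trivial handles.
\end{lemma}

\begin{proof}
L.~Rudolph proved that every Seifert matrix is realized by a quasipositive surface \cite{Rud1}, and that every quasipositive surface is a subsurface of the fiber of a $(q,q)$-torus link \cite{Rud3}. Adding squares to a singularity changes its Seifert form only by a sign \cite{Sak}. Hence, for some $q$, the fiber $F\sse S^{2m+1}$ of
$$z_1^q+z_2^q+z_3^2+\dots+z_n^2$$
carries classes $a,b\in H_m(F)$ with Seifert matrix $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$.

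Since $F$ is $(m-1)$-connected and $m\geq3$, these classes are represented by embedded spheres meeting once. A neighborhood of their union is a handlebody with two $m$-handles. Its isotopy class in $S^{2m+1}$ is determined by the Seifert matrix \cite[proof of Lemma 3]{Lev}, so it is the standard punctured $S^m\times S^m$.

Now consider a smoothing of this singularity. Inside the Milnor ball, it is isotopic to $F$ with its interior pushed onto a smaller concentric sphere. Take the two compressing disks of the standard $S^m\times S^m$ in that sphere, and push their interiors into the open inner ball. There they miss the hypersurface, and so they form a trivial handle.

Finally, choose a finite map $M\lr\CP^n$ that pulls back $\mathcal O(1)$ to $\cL$, and affine coordinates centered at a regular value. Let $g$ be a polynomial of degree $\lfloor k/q\rfloor$ with simple roots near $0$. The polynomial
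$$g(z_1)^q+g(z_2)^q+z_3^2+\dots+z_n^2$$
defines a section of $\cL^k$ with at least $\lfloor k/q\rfloor^2$ singular points of the above type. A nearby smooth divisor has a trivial handle near each of them, and all smooth divisors in $|\cL^k|$ are isotopic.
\end{proof}

\section{Non-isotopic symplectic hypersurfaces}\label{sec:mainproof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Give $\cL$ a Hermitian metric of curvature $-2\pi i\omega$. By Lemma \ref{lem:topU}, after scaling down the Liouville form $\la_Q$ and the disks, $Q\times(D^2)^{n-3}$ embeds symplectically in a Darboux ball of $M$. Let $(I_j,\theta_j)$ be action--angle coordinates on the disks, with $\theta_j\in\R/\Z$. The product is simply connected, so over it $\cL$ has a unitary trivialization in which
$$\nabla=d-2\pi i\Big(\la_Q+\sum_jI_j\,d\theta_j\Big).$$
For a large integer $N$, the product contains
$$U=Q\times\Big\{\big|I_j-\tfrac1N\big|\leq\tfrac1{2N}\ \text{ for all }j\Big\},\qquad\la=\la_Q+\sum_j\big(I_j-\tfrac1N\big)\,d\theta_j.$$
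This is the Liouville domain of Construction \ref{con:U}. Multiplying the trivializing section of $\cL^N|_U$ by $\exp(2\pi i\sum\theta_j)$ gives $\nabla=d-2\pi iN\la$. For every large multiple $k$ of $N$, Proposition \ref{prop:avoid} and Lemma \ref{lem:topU} now provide a taut symplectic hypersurface $X$ dual to $k\,c_1(\cL)$.

Let $X_0\in|\cL^k|$ be a smooth divisor. It is taut and homologous to $X$. The Chern classes of a symplectic hypersurface are given by the adjunction formula, so $\chi(X)=\chi(X_0)$. For $k$ large, Lemma \ref{lem:many} supplies the trivial handles required in Theorem \ref{thm:smooth}. Hence $X$ is smoothly isotopic to $X_0$, which is the first property.

For the second, suppose that a symplectomorphism $\Phi$ maps $X$ to a complex hypersurface $X'$. Then $X'$ is dual to $k[\omega]$. Since $M$ is simply connected, $X'$ is the zero set of a holomorphic section $s$ of $\cL^k$. The exhausting function $\varphi=-(4\pi k)^{-1}\log|s|^2$ satisfies $dd^c\varphi=\omega$ on $M\setminus X'$.

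By Proposition \ref{prop:avoid}, the form $\Phi_*\la$ on $\Phi(U')$ extends to a primitive of $\omega$ on $M\setminus X'$. The fundamental group of $M\setminus X'$ is finite, so this primitive differs from $d^c\varphi$ by an exact form. Thus $\Phi$ embeds $U'$ exactly into a regular sublevel set of $\varphi$. This is a Stein domain, and its completion is exact symplectomorphic to a Weinstein manifold of finite type \cite{CE}. Composing with the Liouville flows turns the exact embedding of $U'=\phi_{-3}(U)$ into an exact embedding of $U$. This contradicts Proposition \ref{prop:obstruction}.

Finally, an isotopy of closed symplectic submanifolds is induced by an ambient symplectic isotopy \cite{Aur}. Hence $X$ is not isotopic to a complex hypersurface through symplectic hypersurfaces.
\end{proof}

\end{document}
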